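\documentclass[11pt]{article}
\usepackage{enumerate}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{question}{Question}
\numberwithin{question}{section}
\newtheorem{conjecture}[question]{Conjecture}
\newtheorem{problem}[question]{Problem}
\newtheorem{theorem}[question]{Theorem}
\newtheorem{proposition}[question]{Proposition}
\newtheorem{lemma}[question]{Lemma}
\newtheorem{corollary}[question]{Corollary}
\newtheorem{definition}[question]{Definition}
\newtheorem{remark}[question]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
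\newcommand{\cT}{\mathcal{T}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Circ}{\operatorname{Circ}}
\newcommand{\phalf}{p_{\mathrm{half}}}
\newcommand{\puniq}{p_{\mathrm{uniq}}}
\newcommand{\pexp}{p_{\mathrm{exp}}}
\newcommand{\pins}{p_{\mathrm{ins}}}

\title{On the sharpness of the density threshold for\\ $1$-independent percolation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a random subgraph of $\Z^2$ in which each edge is present with probability at least $p$, and vertex-disjoint sets of edges are independent. If $p$ is large enough to force an infinite cluster, does it already force everything one expects of supercritical percolation? And can this be certified in a finite box?

We prove that three thresholds coincide: the one forcing an infinite cluster in a half-plane, the one forcing a unique infinite cluster in the plane, and the one forcing exponential decay of the dual clusters, uniformly over all models. Their common value is the limit of explicit finite-box criteria. For insertion tolerant models, exponential decay holds as soon as $p$ exceeds the Balister--Bollob\'as threshold $p_{\max}(\Z^2)$. For random transversals of $\Z^2$-partite graphs we obtain the full Harris--Kesten duality. We assume no correlation inequality, no symmetry and no translation invariance. In their place we use a coupling of independent samples and Gromov's topological overlap theorem.
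\end{abstract}

\section{Introduction}
\subsection{Background}
Badakhshian, Falgas-Ravry and Sharifzadeh~\cite{BFS} asked how dense a subgraph of a blow-up of a host graph $H$ must be in order to contain a connected transversal. For complete hosts, their asymptotic conjectures on connectivity and on Hamiltonicity have since been proved by Lengler, Martinsson, Petrova, Schnider, Steiner, Weber and Welzl~\cite{LMPSSWW} and by McGuigan~\cite{McG} respectively. Part of their motivation came from percolation. A random transversal is a \emph{$1$-independent} random subgraph of $H$, meaning that vertex-disjoint sets of edges behave independently. The most important host for such models is $\Z^2$, on which they arise from renormalisation arguments~\cite{BBW}.

Balister and Bollob\'as~\cite{BB} defined $p_{\max}(H)$ as the infimum of the $p$ for which every $1$-independent model on $H$ with edge probabilities at least $p$ has an infinite cluster. Following work in~\cite{BBW,DFH}, the best known bounds are
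\[0.555197\ldots\leq p_{\max}(\Z^2)\leq 0.8457,\]
due to Balister, Johnston, Savery and Scott~\cite{BJSS}. Falgas-Ravry and Pfenninger~\cite{FP} call the determination of this constant the $1$-independent Harris--Kesten problem, and point out that no locally dependent analogue of the Harris--Kesten theorem is known.

For independent percolation, the value $1/2$ comes from self-duality and two structural facts. The first, due to Harris~\cite{Harris}, Russo~\cite{Russo} and Seymour and Welsh~\cite{SW}, is that above the critical point the dual clusters are finite, and indeed have exponential tails. The second, due to Kesten~\cite{Kesten}, is that below the critical point there is an infinite dual cluster. One can ask for these facts without knowing the value of the threshold.

\begin{problem}\label{prob:main}
Is the density threshold for $1$-independent percolation in the plane sharp? That is, does a density which forces percolation also force exponential decay of the dual clusters?
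\end{problem}

The standard planar theory does not apply here. In its general form, due to K\"ohler-Schindler and Tassion~\cite{KT}, it needs both positive association and the symmetries of the lattice. Positive association has been dispensed with for stationary Gaussian fields~\cite{MRV}, while positively associated models of finite range are studied in~\cite{KS}. The recent supercritical sharpness theorem of Diskin, Easo, Radhakrishnan, Sudakov and Tassion~\cite{DERST} concerns independent percolation on transitive graphs. By contrast, a $1$-independent model may be negatively correlated, may obey different rules at every vertex, and may forbid some local configurations altogether. The constructions in~\cite{DFH} make use of this freedom.

\subsection{Setting of this paper}
A \emph{model} is the law of a random set $\omega$ of \emph{open} edges of $\Z^2$. Its \emph{density} is the infimum of its edge probabilities. Let $\LL=\Z^2+(\frac12,\frac12)$ be the dual lattice, and let $\sigma$ be the set of dual edges that cross closed edges. The components of $\omega$ and $\sigma$ are the \emph{clusters} and the \emph{dual clusters}. All distances are $\ell^\infty$-distances.

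A model has \emph{range $k$} if two sets of edges are independent whenever their sets of midpoints are at distance greater than $k$. Every $1$-independent model has range $1$. A family of models has \emph{exponential decay} if there are $c,C>0$ such that
\[\PP(v\text{ is joined in $\sigma$ to a vertex at distance }n)\leq Ce^{-cn}\]
for every model in the family, every $v\in\LL$ and every $n$.

We use two operations on models. To \emph{thin} a model at rate $s$ is to close each edge independently with probability $1-e^{-s}$. We write $\sigma_s$ for the resulting dual configuration. To \emph{splice} a sequence of models along disjoint sets of edges $F_1,F_2,\ldots$ is to sample the $i$th model on $F_i$, independently for each $i$, and to leave all other edges open.

\begin{definition}[Admissible classes]
A class $\cC$ of models with a common finite range is \emph{admissible} if it is closed under automorphisms of $\Z^2$, weak limits, thinning and splicing. We write $\cC_p$ for its members of density at least $p$.
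\end{definition}

\noindent The $1$-independent models form an admissible class, as do the models of range $k$. A third example comes from~\cite{BFS}. A (weighted) $\Z^2$-partite graph has a finite probability space of vertices for each site of $\Z^2$, and a bipartite graph for each edge. Choosing one vertex independently at each site gives a \emph{random transversal}, whose density is the partite density of the graph. The laws of random transversals, together with their weak limits, form an admissible class $\cT$.

\begin{definition}[Thresholds]
Let $\cC$ be admissible and let $\HH=\Z\times\Z_{\geq0}$. We define $\phalf$, $\puniq$ and $\pexp$ as the infima of the $p$ for which, respectively,
\begin{enumerate}[(i)]
\item every model in $\cC_p$ almost surely has an infinite open path in $\HH$;
\item every model in $\cC_p$ almost surely has exactly one infinite cluster in $\Z^2$;
\item $\cC_p$ has exponential decay.
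\end{enumerate}
\end{definition}

\noindent For the $1$-independent models we have $\phalf=p_{\max}(\HH)$. Finally, for a family $\cM$, let $\kappa_n(\cM)$ be the supremum, over all its models and all dual rectangles with side lengths $n$ and $3n$, of the probability that $\sigma$ joins the two long sides inside the rectangle. Set
\[p_n:=\inf\{p:\ \kappa_n(\cC_p)\leq 2^{-50}\}.\]

\subsection{Results}
Our main result answers Problem~\ref{prob:main} when percolation is taken to mean either an infinite cluster in a half-plane or a unique infinite cluster in the plane.

\begin{theorem}\label{thm:main}
For the class of $1$-independent models, and more generally for every admissible class,
\[\phalf=\puniq=\pexp=\lim_{n\to\infty}p_n.\]
\end{theorem}

\noindent We denote the common value by $p_c(\cC)$. So for $p>p_c$ all models have exponentially small dual clusters, with constants depending only on $p$ and the class. For $p<p_c$ some model fails to percolate in $\HH$.

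\begin{remark}
For the $1$-independent models, $p_n$ is defined by finitely many polynomial conditions on a probability measure on a finite set. By the Tarski--Seidenberg theorem it is an effectively computable algebraic number. Lemma~\ref{lem:finite} gives $p_n\geq p_c$ for $n\geq2$. Hence every strict upper bound on $p_{\max}(\HH)$ has a finite certificate.
\end{remark}

A model is \emph{$\tau$-insertion tolerant} if each edge is open with conditional probability at least $\tau$ given all the other edges. It is \emph{insertion tolerant} if this holds for some $\tau>0$. For these models the mere existence of an infinite cluster in $\Z^2$ is enough. Let $\pins$ be the infimum of the $p$ for which every insertion tolerant model in $\cC_p$ almost surely has an infinite cluster.

\begin{theorem}\label{thm:ins}
Let $\cC$ be admissible, $p>\pins$ and $\tau>0$. Then the family of $\tau$-insertion tolerant models in $\cC_p$ has exponential decay. In particular, this holds for $1$-independent models whenever $p>p_{\max}(\Z^2)$.
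\end{theorem}

\noindent For $\Z^2$-partite graphs we can add Kesten's half of the picture.

\begin{theorem}[Harris--Kesten duality for transversals]\label{thm:trans}
If $p>p_c(\cT)$, then every model in $\cT_p$ almost surely has a unique infinite cluster and no infinite dual cluster. If $p<p_c(\cT)$, then some model in $\cT_p$ has an infinite dual cluster with positive probability.
\end{theorem}

These theorems rest on a dichotomy which needs no closure properties, and so applies even to a single model. An \emph{$\ell$-path} or \emph{$\ell$-cycle} is a dual path or cycle with at most $\ell$ edges outside $\sigma$. Given the range $k$, we put
\[r:=k+1\qquad\text{and}\qquad L:=8r+5.\]
For $x\in\Z^2$, let $\Circ(x,m)$ be the event that some $L$-cycle surrounds $x$ and stays at distance greater than $m$ from it. We say that a family $\cM$ \emph{percolates robustly} if
\[\delta(m):=\sup_{\cM}\ \sup_{x\in\Z^2}\PP(\Circ(x,m))\longrightarrow0\qquad\text{as }m\to\infty.\]

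\begin{theorem}\label{thm:dich}
Let $\cM$ be a family of models of range $k$ that percolates robustly. Then either $\cM$ has exponential decay, or some weak limit of translates of models in $\cM$ has at least two infinite clusters with positive probability.
\end{theorem}

\noindent The second alternative does occur: close the edges crossing one infinite line and open all others.

We do not determine the numerical value of any of these thresholds. We also leave open whether $p_{\max}(\Z^2)=p_{\max}(\HH)$, which would remove insertion tolerance from the last sentence of Theorem~\ref{thm:ins}.

\subsection{Organisation of the paper}
Section~\ref{sec:prelim} contains two standard facts and our main coupling: after changing a bounded number of edges, one sample can imitate three independent ones. In Section~\ref{sec:points} we show that if exponential decay fails, then two distant \emph{fixed} dual vertices are joined with probability bounded away from zero. This is where Gromov's theorem enters. In Section~\ref{sec:necks} we show that such a connection must pass through fixed bottlenecks, and deduce Theorem~\ref{thm:dich}. Theorems~\ref{thm:main} and~\ref{thm:ins} are proved in Section~\ref{sec:thresholds}, and Theorem~\ref{thm:trans} in Section~\ref{sec:trans}. Section~\ref{sec:open} lists some open problems.

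\subsection{Notions and notation}
We write $\Lambda_m(x)=\{y\in\Z^2:|y-x|\leq m\}$, and $\sigma[W]$, $\LL[W]$ for subgraphs induced by $W$. For $A\subseteq\LL$, let $A^+$ be the set of dual vertices within distance $r$ of $A$. In a model of range $k$,
\begin{equation}\label{eq:indep}
\text{the dual edges with an end in $A$ are independent of those with no end in $A^+$.}
\end{equation}
Sets of dual edges are added modulo $2$. A finite set of dual edges with all degrees even \emph{surrounds} $x\in\Z^2$ if an infinite path from $x$ crosses it an odd number of times. In that case it contains a cycle surrounding $x$.

A \emph{strip of height $n$} consists of $n+1$ consecutive rows, or columns, of $\LL$. In arguments we speak of rows. A connected subgraph of the strip is \emph{crossing} if it meets the first and last rows. A set $D$ in the strip is \emph{crossed} if $\sigma[D]$ has a crossing component.

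A \emph{dual half-plane} consists of a row or column of $\LL$, its \emph{boundary}, and all vertices on one side of it. If $z$ lies on the boundary, an \emph{$m$-arch over $z$} is a path in the half-plane which stays at distance greater than $m$ from $z$, and whose ends lie on the boundary on opposite sides of $z$.

\section{Preliminaries}\label{sec:prelim}
\subsection{Exponential decay}
\begin{lemma}\label{lem:finite}
Let $\cM$ be a family of models of range $k$. If $\kappa_n(\cM)\leq2^{-50}$ for some $n>k$, then $\cM$ has exponential decay. Conversely, exponential decay implies $\kappa_n(\cM)\to0$.
\end{lemma}
\begin{proof}
Partition $\LL$ into a grid of blocks of $n\times n$ vertices, and enclose each block in the same way in a square of side length $n$. Call a block \emph{bad} if $\sigma$ joins this square to the boundary of the concentric square of side length $3n$. This has probability at most $4\kappa_n\leq 2^{-48}$. Blocks whose indices agree modulo $4$ are bad independently.

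If $v$ is joined to distance $t\geq4n$, then a self-avoiding sequence of $\ell=\lfloor t/n\rfloor$ adjacent bad blocks starts at the block of $v$. This has probability at most $4^\ell(2^{-48})^{\ell/16}=2^{-\ell}$. The converse is a union bound.
\end{proof}

\begin{lemma}\label{lem:easy}
A model with exponential decay almost surely has an infinite open path in $\HH$ and exactly one infinite cluster in $\Z^2$.
\end{lemma}
\begin{proof}
By the Borel--Cantelli lemma, almost surely only finitely many $v\in\LL$ are joined in $\sigma$ to distance $|v|/2$. Two infinite clusters would be separated by an infinite path of $\sigma$. If $\HH$ had no infinite open path, then for every $m$ there would be an $m$-arch in $\sigma$ over $(\frac12,-\frac12)$. Both are therefore impossible.
\end{proof}

\subsection{Patching independent samples together}
Positive association is normally used to show that likely paths are likely to occur simultaneously. The next lemma is our substitute. It develops the familiar device of exploring a cluster and using fresh randomness outside it, as in~\cite{DT}.

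For $W\subseteq\LL$, let $\widetilde W$ be the union of all rectangles with two opposite corners in $W$ at distance at most $r$. Then $\widetilde W$ lies within distance $r$ of $W$, and inside any dual half-plane containing $W$.

\begin{lemma}[Patching lemma]\label{lem:patch}
Let $\sigma$ have range $k$, let $W\subseteq\LL$ be finite, and let $K$ be a connected subgraph of $\LL[W]$ with a vertex $o$. Let $\cA$ be an event of positive probability, determined by the edges with an end in $V(K)$, on which $E(K)\subseteq\sigma$. Let $\sigma',\sigma''$ be independent unconditioned copies of $\sigma$, and let $Y$ be the set of vertices joined to $K$ in $\sigma'[W]$ or in $\sigma''[W]$.

Then $(\sigma',\sigma'')$ can be coupled with $\sigma$ conditioned on $\cA$ so that every vertex of $Y$ is joined to $o$ by a $(4r+2)$-path of $\sigma$ inside $\widetilde W$.
\end{lemma}
\begin{proof}
Write $A=V(K)$. For a configuration $\zeta$, let $X(\zeta)$ be the union of the vertex sets of those components of $\zeta[W\setminus A^+]$ which contain a lattice neighbour of $W\cap A^+$. For $X\subseteq W\setminus A^+$, let $F_1(X)$ be the set of edges inside $W\setminus A^+$ with an end in $X$, and let $F_2(X)$ be the set of edges inside $W\setminus(A\cup X)^+$.

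The event $\{X(\sigma)=X\}$ is determined by $\sigma\cap F_1(X)$. By~\eqref{eq:indep}, for each fixed $X$ the event $\cA$ and the configurations $\sigma\cap F_1(X)$ and $\sigma\cap F_2(X)$ are mutually independent. Hence, for all $X,\zeta_1,\zeta_2$,
\begin{multline*}
\PP\bigl(X(\sigma)=X,\ \sigma\cap F_1(X)=\zeta_1,\ \sigma\cap F_2(X)=\zeta_2\mid\cA\bigr)\\
=\PP\bigl(X(\sigma')=X,\ \sigma'\cap F_1(X)=\zeta_1,\ \sigma''\cap F_2(X)=\zeta_2\bigr).
\end{multline*}
So we may couple the samples so that, with $X=X(\sigma')$, we have $\sigma=\sigma'$ on $F_1(X)$ and $\sigma=\sigma''$ on $F_2(X)$.

Define the \emph{cost} of a vertex as the least $\ell$ such that an $\ell$-path inside $\widetilde W$ joins it to $o$. Vertices of $A$ have cost $0$. So vertices of $W\cap A^+$ have cost at most $2r$, vertices of $X$ have cost at most $2r+1$, and vertices of $W\cap(A\cup X)^+$ have cost at most $4r+1$.

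A vertex joined to $K$ in $\sigma'[W]$ lies in $A^+\cup X$. If a vertex is joined to $K$ in $\sigma''[W]$, follow such a path from it until it first enters $(A\cup X)^+$. All edges but the last lie in $F_2(X)$, and hence in $\sigma$. So its cost is at most $4r+2$.
\end{proof}

\begin{corollary}\label{cor:patch}
If in addition $\dist(W,x)>m>r$ for some $x\in\Z^2$, then
\[\PP\bigl(\cA\cap\Circ(x,m-r)\bigr)\geq\PP(\cA)\cdot\PP\bigl(\LL[Y]\text{ contains a cycle surrounding }x\bigr).\]
\end{corollary}
\begin{proof}
In the coupling, let $P_v$ be the path from $v\in Y$ to $o$. A cycle $C$ in $\LL[Y]$ is the sum of the sets $P_u+uv+P_v$ over its edges $uv$, and each of these sets has even degrees. If $C$ surrounds $x$, then so does one of them. That set has at most $2(4r+2)+1=L$ edges outside $\sigma$, and lies at distance greater than $m-r$ from $x$.
\end{proof}

\section{From crossings to fixed endpoints}\label{sec:points}
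In this section and the next, $\cM$ is a family of models of range $k$ that percolates robustly.

\begin{proposition}\label{prop:points}
If $\cM$ does not have exponential decay, then there is $c>0$ with the following property. For every $N$ there are a model in $\cM$, a finite set $D\subseteq\LL$ and vertices $a,b\in D$ with $|a-b|\geq N$ such that
\[\PP(a\text{ is joined to }b\text{ in }\sigma[D])\geq c.\]
\end{proposition}

Lemma~\ref{lem:finite} provides likely crossings, but their position may be very random. We show that a crossing whose position is spread out can be confined to either of two disjoint regions. Lack of space then prevents this from happening at every scale.

\subsection{Splitting a random crossing}
We use the planar case of the topological overlap theorem~\cite{Gromov}. See~\cite{DKW} for a detailed exposition.

\begin{theorem}[Gromov]\label{thm:gromov}
There is $c_0\in(0,1]$ such that, for every $n\geq3$ and every continuous map from the $2$-skeleton of the simplex with $n$ vertices to $\mathbb{R}^2$, some point lies in the images of at least $c_0\binom n3$ of the triangles.
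\end{theorem}

\noindent Put $\eta:=c_0/36$. Below, all events and random components are functions of $\sigma$.

\begin{lemma}[Splitting lemma]\label{lem:split}
For every $q>0$ there is $m$ such that the following holds for every model in $\cM$. Let $D$ be a finite subset of a strip, let $\cE$ be an event with $\PP(\cE)\geq q$, and let $\mathbf K$ be a crossing component of $\sigma[D]$, chosen on $\cE$ by any rule. Then either
\begin{enumerate}[(i)]
\item there is $x\in\Z^2$ with $\PP(\dist(\mathbf K,x)\leq m\mid\cE)\geq\eta$, or
\item there are disjoint $D_1,D_2\subseteq D$ with $\PP(V(\mathbf K)\subseteq D_i\mid\cE)\geq\eta$ for $i=1,2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that both fail for some $m>r$. We shall bound $\delta(m-r)$ from below by a positive constant depending only on $q$ and $k$. Let $\pi$ be the law of $\mathbf K$ given $\cE$.

\medskip\noindent\textbf{Step 1: independent samples usually meet.} In each crossing subgraph $K$, fix a crossing path that meets the first and last rows only at its ends. It divides the rest of the strip into a left and a right side. Any crossing subgraph disjoint from $K$ lies on one of these sides. Of two disjoint crossing subgraphs, one lies to the left of the other, namely the one whose path starts further left.

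As (ii) fails, every $K$ has a side that contains $\mathbf K$ with $\pi$-probability less than $\eta$. Without loss of generality, the left side has this property for a set of $K$ of $\pi$-measure at least $1/2$. Let $\nu\leq2\pi$ be $\pi$ conditioned on this set. Two independent samples from $\nu$ are disjoint with probability at most $4\eta$. As (i) fails, one sample comes within distance $m$ of any given $x\in\Z^2$ with probability at most $2\eta$.

\medskip\noindent\textbf{Step 2: three samples surround a fixed point.} Take a list $K_1,\ldots,K_n$ whose empirical distribution tends to $\nu$ as $n\to\infty$. Map vertex $i$ of the simplex to a vertex of $K_i$. If $K_i$ and $K_j$ meet, map the edge $ij$ to a path in $K_i\cup K_j$. Map the other edges to arbitrary paths with the right ends. If $K_i,K_j,K_l$ meet pairwise, then their union, together with its bounded faces, is simply connected. Extend the map to the triangle $ijl$ inside this set, and extend it arbitrarily to the other triangles.

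Let $z$ be the point given by Theorem~\ref{thm:gromov}, and let $x\in\Z^2$ satisfy $|x-z|\leq\frac12$. Discard the triples that contain a disjoint pair, and those with a member within distance $m$ of $x$. They make up a proportion at most $12\eta+6\eta+o(1)=c_0/2+o(1)$. For any remaining triple whose image contains $z$, the points $x$ and $z$ lie in the same bounded face of $K_i\cup K_j\cup K_l$. In particular $x$ ranges over a finite set, so we may fix it along a subsequence of $n$.

Put $W=\{v\in D:|v-x|>m\}$. We have shown that, with probability at least $c_0/2$,
\begin{equation}\label{eq:triple}
\parbox{0.82\textwidth}{three independent samples from $\nu$ lie in $W$ and meet pairwise, and their union contains a cycle surrounding $x$.}
\end{equation}

\noindent\textbf{Step 3: one sample surrounds that point.} For $K$ in the support of $\nu$ with $V(K)\subseteq W$, let $\cA_K$ be the event that $K$ is a component of $\sigma[D]$. It is determined by the edges with an end in $V(K)$, and
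\begin{equation}\label{eq:dom}
\PP(\cA_K)\geq\PP(\cE,\ \mathbf K=K)\geq\tfrac q2\,\nu(K).
\end{equation}
Let $g(K)$ be the probability that $\LL[Y]$ contains a cycle surrounding $x$, with $Y$ as in Lemma~\ref{lem:patch}. A component of $\sigma'[D]$ or $\sigma''[D]$ that lies in $W$ and meets $K$ has all its vertices in $Y$. So~\eqref{eq:triple} and~\eqref{eq:dom} give $\sum_K\nu(K)g(K)\geq(q/2)^2c_0/2$. Now set
\[Z:=\sum_K w_K\mathbf 1_{\cA_K},\qquad\text{where } w_K:=\frac{q\,\nu(K)}{2\,\PP(\cA_K)}\leq1.\]
Then $\EE Z\leq1$, and Corollary~\ref{cor:patch} gives
\[\EE\bigl[Z\,\mathbf 1_{\Circ(x,m-r)}\bigr]\geq\sum_K w_K\PP(\cA_K)g(K)\geq(q/2)^3c_0/2.\]

If $\dist(K,K')>r$, then $\cA_K$ and $\cA_{K'}$ are independent. To bound the other terms of $\EE Z^2$, order the crossing components of $\sigma[D]$ from left to right. Two of them at distance at most $r$ are joined in the strip by a lattice path of length at most $2r$, which meets every crossing component between them. So each is within distance $r$ of at most $4r+1$ crossing components, itself included. Thus
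\[\EE Z^2\leq(\EE Z)^2+(4r+1)\EE Z\leq4r+2.\]
By the Cauchy--Schwarz inequality, $\delta(m-r)\geq(q/2)^6(c_0/2)^2/(4r+2)$. This is false for large $m$.
\end{proof}

\begin{corollary}\label{cor:split}
In Lemma~\ref{lem:split}, suppose that $\PP(\cE)\geq\eta^{-7}q$. Then either
\begin{enumerate}[(i)]
\item there is $x\in\Z^2$ with $\PP(\dist(\mathbf K,x)\leq m\mid\cE)\geq\eta^7$, or
\item there is $D'\subseteq D$ with $|D'|\leq|D|/128$ and $\PP(V(\mathbf K)\subseteq D'\mid\cE)\geq\eta^7$.
\end{enumerate}
\end{corollary}
\begin{proof}
Apply the lemma. In its case (ii), replace $D$ by the smaller of the sets $D_i$ and $\cE$ by $\cE\cap\{V(\mathbf K)\subseteq D_i\}$. On this event $\mathbf K$ is also a component of $\sigma[D_i]$. Continue until case (i) occurs or seven replacements have been made.
\end{proof}

\subsection{A volume argument}
\begin{proof}[Proof of Proposition~\ref{prop:points}]
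Let $\beta=\min\{2^{-50},\eta^{14}\}$, and let $m$ be given by Lemma~\ref{lem:split} with $q=\eta^{14}\beta$. For $8^j>k$, let $V_j$ be the least size of a subset of a strip of height $8^j$ that is crossed with probability at least $\beta$ in some model of $\cM$. By Lemma~\ref{lem:finite}, we have $1\leq V_j\leq8\cdot64^j$. Hence
\[V_{j+1}<128\,V_j\qquad\text{for infinitely many }j.\]
Take such a $j$ with $h:=8^j\geq N$, and take a model and a set $D$ attaining $V_{j+1}$. We claim that
\begin{equation}\label{eq:small}
\parbox{0.82\textwidth}{no set $D'$ of size at most $|D|/128$ in a strip of height $3h$ is crossed with probability at least $\eta^{14}\beta$.}
\end{equation}
Indeed, such a strip contains two strips of height $h$ at distance $h>k$. The parts of $D'$ in these two strips are crossed independently. So one of them would be crossed with probability at least $(\eta^{14}\beta)^{1/2}\geq\beta$, although $|D'|<V_j$.

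Number the rows of the strip containing $D$ from $0$ to $8h$. Let $D_-$ and $D_+$ be the parts of $D$ in rows $0$ to $3h$ and in rows $5h$ to $8h$. On the event $\cE$ that $D$ is crossed, choose a crossing path. It has subpaths crossing $D_-$ and $D_+$. Let $\mathbf K_-$ and $\mathbf K_+$ be the components of $\sigma[D_-]$ and $\sigma[D_+]$ containing them.

Apply Corollary~\ref{cor:split} to $\mathbf K_-$ and $\cE$. Case (ii) is excluded by~\eqref{eq:small}. So there is $x_-$ such that $\cE':=\cE\cap\{\dist(\mathbf K_-,x_-)\leq m\}$ has probability at least $\eta^7\beta$. Apply the corollary again, to $\mathbf K_+$ and $\cE'$. Case (ii) is again excluded. So there is $x_+$ such that, with probability at least $\eta^{14}\beta$, the graph $\sigma[D]$ joins a vertex of $D_-$ within distance $m$ of $x_-$ to a vertex of $D_+$ within distance $m$ of $x_+$.

There are at most $(2m)^4$ such pairs of vertices, each at distance at least $2h$. We may therefore take $c=\eta^{14}\beta/(2m)^4$.
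\end{proof}

\section{Bottlenecks}\label{sec:necks}
For $a\in\LL$, let $\Gamma_t(a)$ be the cycle in $\Z^2$ that bounds the box $\Lambda_t(a+(\frac12,\frac12))$. It separates $a$ from $b$ when $1\leq t\leq|a-b|-1$. The next proof is a discrete intermediate value argument, in the spirit of the mid-point argument in~\cite[Section 4]{DERST}.

\begin{lemma}\label{lem:neck}
For every $\alpha>0$ there is $m$ such that the following holds for every model in $\cM$. If $a,b\in\LL$ and $1\leq t\leq|a-b|-1$, then there is $x\in\Gamma_t(a)$ with
\[\PP(\sigma\text{ contains an $a$--$b$ path at distance greater than $m$ from }x)\leq\alpha.\]
\end{lemma}
\begin{proof}
Choose $m>r+1$ with $\delta(m-1-r)\leq\alpha^2/4$. Write $\Gamma_t(a)=x_0x_1\ldots x_\ell$, where $x_\ell=x_0$, and fix an infinite path in $\Z^2$ from $x_0$. For a dual $a$--$b$ path $\gamma$, let $s_i(\gamma)\in\Z/2\Z$ be the number of times $\gamma$ is crossed by the walk that follows $x_ix_{i-1}\ldots x_0$ and then this infinite path. Since $\Gamma_t(a)$ separates $a$ from $b$, we have $s_\ell=s_0+1$.

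Let $\cJ_i^j$ be the event that $\sigma$ contains an $a$--$b$ path $\gamma$ with $s_i(\gamma)=j$ at distance greater than $m-1$ from $x_i$. If $s_i(\gamma')\neq s_i(\gamma'')$, then $\gamma'+\gamma''$ surrounds $x_i$. Apply Corollary~\ref{cor:patch} with $K=\{a\}$, with $\cA$ the sure event, and with $W$ increasing to $\{v:|v-x_i|>m-1\}$. We get
\[\PP(\cJ_i^0)\,\PP(\cJ_i^1)\leq\delta(m-1-r)\leq\alpha^2/4.\]
(If $|a-x_i|\leq m-1$, both events are empty.) So we can choose $j_i$ with $\PP(\cJ_i^{j_i})\leq\alpha/2$. Since $\cJ_\ell^{j+1}=\cJ_0^j$, we can take $j_\ell=j_0+1$. Then $j_i\neq j_{i+1}$ for some $i$.

An $a$--$b$ path $\gamma$ at distance greater than $m$ from $x_i$ does not cross $x_ix_{i+1}$, so $s_i(\gamma)=s_{i+1}(\gamma)$. If $\sigma$ contains such a path, then one of $\cJ_i^{j_i}$ and $\cJ_{i+1}^{j_{i+1}}$ occurs. Take $x=x_i$.
\end{proof}

A bottleneck for dual paths has a large cluster on each side of it. For $R>M$, let $\cB(x,M,R)$ be the event that two distinct components of $\omega[\Lambda_R(x)]$ each join $\Lambda_M(x)$ to the boundary of $\Lambda_R(x)$. This event decreases as $R$ grows.

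\begin{lemma}\label{lem:two}
Let $R>m+1$, and let $a,b\in\LL$ be at distance greater than $R$ from $x\in\Z^2$. If $\sigma$ contains an $a$--$b$ path, and every such path comes within distance $m$ of $x$, then $\cB(x,m+1,R)$ occurs.
\end{lemma}
\begin{proof}
Let $\gamma$ be an $a$--$b$ path in $\sigma$. It crosses an even number of sides of every face of $\Lambda_R(x)$. So the edges of $\Lambda_R(x)$ that it crosses form the cut of a partition $\Lambda_R(x)=S_0\sqcup S_1$. Every component of $\omega[\Lambda_R(x)]$ lies in $S_0$ or in $S_1$.

Suppose that $\cB(x,m+1,R)$ fails. Then, after relabelling, no component meeting $S_1\cap\Lambda_{m+1}(x)$ reaches the boundary of $\Lambda_R(x)$. Let $U$ be the union of these components, and let $\partial U$ be the set of dual edges crossing the edges that leave $U$. Then $\partial U\subseteq\sigma$, and $\partial U$ has even degrees. So $\gamma+\partial U$ contains an $a$--$b$ path of $\sigma$. Since $U\cap\Lambda_{m+1}(x)=S_1\cap\Lambda_{m+1}(x)$, this path crosses no edge of $\Lambda_{m+1}(x)$. It therefore stays at distance greater than $m$ from $x$, a contradiction.
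\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dich}]
Suppose that $\cM$ does not have exponential decay. Take $c$ from Proposition~\ref{prop:points}, and $m$ from Lemma~\ref{lem:neck} with $\alpha=c/2$. Given $R>m+1$, apply the proposition with $N=2R+6$, and then Lemma~\ref{lem:neck} with $t=\lfloor|a-b|/2\rfloor$. By Lemma~\ref{lem:two}, some translate $\mu_R$ of a model in $\cM$ gives $\cB(0,m+1,R)$ probability at least $c/2$.

These events are nested, and each depends on finitely many edges. So a subsequential weak limit of the $\mu_R$ gives their intersection probability at least $c/2$. On the intersection, one pair of vertices of $\Lambda_{m+1}(0)$ witnesses $\cB(0,m+1,R)$ for infinitely many $R$. These two vertices lie in distinct infinite clusters.
\end{proof}

\section{Equality of the thresholds}\label{sec:thresholds}
Fix an admissible class $\cC$.

\subsection{The plane}
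\begin{lemma}\label{lem:robust}
Let $\cM\subseteq\cC_p$ and $0<p'<p$.
\begin{enumerate}[(i)]
\item If every model in $\cC_{p'}$ almost surely has an infinite cluster, then $\cM$ percolates robustly.
\item If all models in $\cM$ are $\tau$-insertion tolerant for some fixed $\tau>0$, then in (i) it is enough to assume that the insertion tolerant models in $\cC_{p'}$ have an infinite cluster.
\item If $p'>\phalf$, then for each fixed $\ell$ the probability that some $\ell$-path is an $m$-arch over $z$ tends to $0$ as $m\to\infty$, uniformly over $\cC_p$, all dual half-planes and all boundary vertices $z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\varepsilon=1-p'/p$. If $\cM$ does not percolate robustly, then there is $d>0$ such that, for every $m$, some translate of a model in $\cM$ has $\PP(\Circ(0,m))>d$. The inequality remains true if the cycle is required to lie in a large enough finite annulus. Close each edge independently with probability $\varepsilon$. The resulting model lies in $\cC_{p'}$, and with probability at least $d\varepsilon^L$ it has a cycle of $\sigma$ in this annulus surrounding $0$.

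Splice infinitely many such models along disjoint annuli. Almost surely infinitely many of the annuli contain a cycle of $\sigma$ surrounding $0$, so all clusters are finite. This proves (i). If we start from $\tau$-insertion tolerant models, then the spliced model is $(1-\varepsilon)\tau$-insertion tolerant, which proves (ii).

For (iii), use an automorphism to move $z$ to $(\frac12,-\frac12)$ and the half-plane above it. Then argue in the same way with half-annuli. The spliced model almost surely has $m$-arches in $\sigma$ over $z$ for all $m$, and so has no infinite open path in $\HH$.
\end{proof}

\begin{proposition}\label{prop:uniq}
We have $\pexp\leq\puniq$.
\end{proposition}
\begin{proof}
Let $p>\puniq$. By Lemma~\ref{lem:robust}(i), the family $\cC_p$ percolates robustly. It is closed under translations and weak limits, so the second alternative of Theorem~\ref{thm:dich} is impossible.
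\end{proof}

Let $\cE$ be an event that depends on finitely many edges and is increasing in $\sigma$. A dual edge $e$ is \emph{pivotal} for a configuration if $\cE$ fails there but holds once $e$ is added. Under thinning, each edge joins $\sigma_s$ at an independent exponential time of mean $1$. Hence
\begin{equation}\label{eq:russo}
\frac{d}{ds}\PP(\sigma_s\in\cE)=\sum_e\PP(e\text{ is pivotal for }\sigma_s).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:ins}]
Let $\cM$ be the family in question, and choose $\varepsilon>0$ with $pe^{-\varepsilon}>\pins$. Let $\cM'$ consist of the thinnings of models in $\cM$ at rates $s\in[0,\varepsilon]$. These are $\tau'$-insertion tolerant, where $\tau'=\tau e^{-\varepsilon}$. By Lemma~\ref{lem:robust}(ii), the family $\cM'\supseteq\cM$ percolates robustly.

Suppose that $\cM$ does not have exponential decay. Take $c$ from Proposition~\ref{prop:points} applied to $\cM$, and $m$ from Lemma~\ref{lem:neck} applied to $\cM'$ with $\alpha=c/2$. For large $N$, take a model and $D,a,b$ as in the proposition, and let $\cE$ be the event that $a$ is joined to $b$ inside $D$. By the mean value theorem, the derivative in~\eqref{eq:russo} is at most $1/\varepsilon$ for some $s\in[0,\varepsilon]$.

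For each multiple $t$ of $2m+3$ in $[1,N-1]$, apply Lemma~\ref{lem:neck} to $\sigma_s$ to obtain $x_t\in\Gamma_t(a)$. Let $B_t$ be the set of dual edges with an end within distance $m$ of $x_t$. These sets are disjoint, and have a common size $B=B(m)$.

With probability at least $c/2$, we have $\sigma_s\in\cE$ and $\sigma_s\setminus B_t\notin\cE$. In that case, delete the edges of $B_t$ one at a time in a fixed order. When $\cE$ first fails, the edge just deleted is pivotal. By insertion tolerance, $\PP(\sigma_s\setminus F\in\cA)\leq(\tau')^{-|F|}\PP(\sigma_s\in\cA)$ for every finite set $F$ and every event $\cA$. Therefore
\[\frac c2\leq(\tau')^{-B}\sum_{e\in B_t}\PP(e\text{ is pivotal for }\sigma_s).\]
Summing over $t$ gives $\frac c2\lfloor\frac{N-1}{2m+3}\rfloor\leq(\tau')^{-B}/\varepsilon$, which is false for large $N$.
\end{proof}

\subsection{The half-plane}
\begin{proposition}\label{prop:half}
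We have $\pexp\leq\phalf$.
\end{proposition}
\begin{proof}
Let $p>\phalf$, and suppose that $\cC_p$ does not have exponential decay. By Lemma~\ref{lem:robust}(i) it percolates robustly, so Proposition~\ref{prop:points} applies and gives a constant $c$. We shall build arches that contradict Lemma~\ref{lem:robust}(iii). In this proof we use integer coordinates $(u,v)$ on $\LL$.

\medskip\noindent\textbf{Step 1: a path starting on the boundary of a half-plane.} Given $N$, take a model and $D,a,b$ from Proposition~\ref{prop:points}. After an automorphism, $b$ lies in the row $v=0$ and $a$ has height at least $N$. On the event that $a$ is joined to $b$ in $\sigma[D]$, choose a path from $a$ to $b$, and let $\gamma$ be its initial segment up to its first visit to that row. Let $z$ be a median of the last vertex of $\gamma$. So $\gamma$ exists and ends weakly to the left of $z$ with probability at least $c/2$, and likewise for the right.

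Suppose that $\gamma$ exists and comes within distance $m$ of $z$ with probability less than $c/4$. Let $W$ be the set of vertices of $D$ in $\{v\geq0\}$ at distance greater than $m$ from $z$. With probability at least $c^2/16$, the graph $\sigma'[W]$ joins $a$ to the boundary row to the left of $z$, and $\sigma''[W]$ joins $a$ to it to the right of $z$. By Lemma~\ref{lem:patch} with $K=\{a\}$, with at least this probability some $L$-path is an $(m-r)$-arch over $z$. Lemma~\ref{lem:robust}(iii) rules this out for a suitable $m$ independent of $N$.

So $\gamma$ comes within distance $m$ of $z$ with probability at least $c/4$. Move $z$ to the origin, and put $\ell_1=2m$ and $c_1=c/4$. For every $N$ we now have a model in $\cC_p$ in which, with probability at least $c_1$, an $\ell_1$-path in $\{v\geq0\}$ joins $(0,0)$ to height $N$.

\medskip\noindent\textbf{Step 2: a path ending at the corner of a quadrant.} Put $c_2=c_1/5$. We claim that there is $\ell_2$ such that, for arbitrarily large $n$, some model in $\cC_p$ satisfies
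\begin{equation}\label{eq:corner}
\PP\bigl(\text{an $\ell_2$-path in $\{u\leq n,\ v\geq0\}$ joins $(0,0)$ to $(n,0)$}\bigr)\geq c_2.
\end{equation}
By Lemma~\ref{lem:robust}(iii), choose $m'$ so that the probability that some $(2\ell_1+1)$-path is an $m'$-arch over a given vertex is always less than $c_2^2$. For $N\geq w>m'$, stop the path from Step 1 when it first reaches the left, right or top side of $[-w,w]\times[0,N]$. One of the following five events has probability at least $c_2$:
\begin{enumerate}[(a)]
\item the path ends on the top side;
\item it comes within distance $m'$ of $(w,0)$, or it does so for $(-w,0)$ (two events);
\item it ends on the right side and stays at distance greater than $m'$ from $(w,0)$, or it does the same on the left (two events).
\end{enumerate}
Case (c) is impossible. Say it holds on the right. Splice the model on $\{v\geq0\}$ with its mirror image on $\{v\leq-1\}$. With probability at least $c_2^2$, the two paths and the edge from $(0,0)$ to $(0,-1)$ form a $(2\ell_1+1)$-path which is an $m'$-arch over $(w,0)$ in $\{u\leq w\}$.

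Suppose that, for some $w$, case (a) holds for arbitrarily large $N$. Extend the path to $(-w,0)$ and $(-w,N)$, and apply the map $(u,v)\mapsto(v,u+w)$. This gives~\eqref{eq:corner} with $n=N$ and $\ell_2=\ell_1+3w$.

Otherwise, for every $w>m'$, case (b) holds for some $N$. Reflect if necessary, and join the path to the corner $(w,0)$ inside the rectangle. This gives~\eqref{eq:corner} with $n=w$ and $\ell_2=\ell_1+2m'$.

\medskip\noindent\textbf{Step 3: an arch.} Take the model in~\eqref{eq:corner} and its images under the maps
\[(u,v)\mapsto(n+v,\ u-n-1)\qquad\text{and}\qquad(u,v)\mapsto(-v,\ u-n-1).\]
Splice them along the disjoint quadrants $\{u\leq n,v\geq0\}$, $\{u\geq n,v\leq-1\}$ and $\{u\leq0,v\leq-1\}$. With probability at least $c_2^3$, these quadrants contain $\ell_2$-paths from $(0,0)$ to $(n,0)$, from $(n,-1)$ to $(n,-n-1)$ and from $(0,-1)$ to $(0,-n-1)$ respectively.

Stop the last two paths when they first reach the row $v=-n$, and attach each to the first by one edge. For large $n$, the result is a $(3\ell_2+2)$-path which is an $\lfloor n/3\rfloor$-arch over $(\lfloor n/2\rfloor,-n)$ in $\{v\geq-n\}$. This contradicts Lemma~\ref{lem:robust}(iii).
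\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:easy} gives $\phalf,\puniq\leq\pexp$. Propositions~\ref{prop:uniq} and~\ref{prop:half} give the reverse inequalities. By Lemma~\ref{lem:finite}, we have $p_n\geq\pexp$ for $n>k$, and $\limsup_n p_n\leq\pexp$.
\end{proof}

\section{Random transversals of $\Z^2$-partite graphs}\label{sec:trans}
For transversals the randomness comes from a product space. We can therefore use the decision tree method of Duminil-Copin, Raoufi and Tassion~\cite{DRT}, with an iteration going back to Menshikov~\cite{Men}. Henry and M\"orters~\cite{HM} apply this method to models with identically distributed vertex types. We need a version that is uniform over all $\Z^2$-partite graphs.

\begin{theorem}[O'Donnell, Saks, Schramm and Servedio~\cite{OSSS}]\label{thm:osss}
Let $\cE$ be an event in a finite product of finite probability spaces. Suppose that a randomised decision tree determines whether $\cE$ occurs, and queries each coordinate with probability at most $\rho$. Let $I_i$ be the probability that resampling coordinate $i$ changes whether $\cE$ occurs. Then $\PP(\cE)(1-\PP(\cE))\leq\rho\sum_iI_i$.
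\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:trans}]
The first statement follows from Theorem~\ref{thm:main}. For the second, let $0<p<p'<1$ and suppose that every model in $\cT_p$ almost surely has no infinite dual cluster. It suffices to show that $\cT_{p'}$ has exponential decay.

Write $p=p'e^{-\varepsilon}$. Let $\theta_n(s)$ be the supremum, over all random transversals of density at least $p'$ and all $v\in\LL$, of the probability that $v$ is joined in $\sigma_s$ to distance $n$. Then $\theta_n(\varepsilon)\to0$. Otherwise a weak limit in $\cT_p$ would have an infinite dual cluster with positive probability.

Fix such a transversal, $v$ and $n$. Let $\cE$ be the event just described, and let $f(s)=\PP(\sigma_s\in\cE)$. We claim that there is $C=C(\varepsilon)$ such that
\begin{equation}\label{eq:diff}
f(s)\leq C\Bigl(\theta_R(s)+\frac Rn\Bigr)f'(s)\qquad\text{whenever } s\in[\varepsilon/2,\varepsilon],\ 1\leq R\leq n\text{ and }\theta_R(s)\leq\tfrac12.
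\end{equation}
The coordinates are the vertices chosen at the sites and the thinning variables of the edges. Choose $j\in\{1,\ldots,n\}$ uniformly, and explore, within distance $n$ of $v$, the dual clusters of the vertices at distance $j$ from $v$. This determines $\cE$. A coordinate is queried only if one of at most four adjacent dual vertices lies in these clusters. So we may take $\rho=4(\theta_R(s)+2R/n)$.

Resampling a coordinate affects a set $F_i$ of at most four edges. So $I_i$ is at most twice the probability that $\sigma_s\notin\cE$ and $\sigma_s\cup F_i\in\cE$. In that case, when we add the edges of $F_i$ one at a time, one of them is pivotal just before it is added. Thinning gives $\PP(\sigma_s\cup F\in\cA)\leq(1-e^{-s})^{-|F|}\PP(\sigma_s\in\cA)$ for every finite $F$ and every event $\cA$. Each edge lies in three of the sets $F_i$, so~\eqref{eq:russo} yields
\[\sum_iI_i\leq6(1-e^{-s})^{-3}f'(s).\]
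As $f(s)\leq\theta_R(s)\leq\frac12$, Theorem~\ref{thm:osss} proves~\eqref{eq:diff}.

Let $d_0$ be the reciprocal of a large integer, and choose $R_0$ with $\theta_{R_0}(\varepsilon)\leq d_0$. Put $s_0=\varepsilon$ and
\[d_{i+1}=d_i^4,\qquad R_{i+1}=R_i/d_i,\qquad s_{i+1}=s_i-\sqrt{d_i}.\]
If $d_0$ is small enough, then $s_i\geq\varepsilon/2$ and $\exp(-1/(2C\sqrt{d_i}))\leq d_{i+1}$ for all $i$. Suppose that $\theta_{R_i}(s_i)\leq d_i$. Integrating~\eqref{eq:diff} over $[s_{i+1},s_i]$, with $R=R_i$ and $n=R_{i+1}$, gives
\[\theta_{R_{i+1}}(s_{i+1})\leq\exp\Bigl(-\frac{\sqrt{d_i}}{2Cd_i}\Bigr)\leq d_{i+1}.\]
By induction $\theta_{R_i}(0)\leq d_i$ for all $i$, and this bound passes to weak limits. Since $R_{i+1}d_{i+1}=d_i^2\cdot R_id_i$, we obtain
\[\kappa_{R_i}(\cT_{p'})\leq(3R_i+1)d_i\longrightarrow0.\]
Lemma~\ref{lem:finite} completes the proof.
\end{proof}

\section{Further open problems}\label{sec:open}
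\subsection{The plane and the half-plane}
Suppose that $p_{\max}(\Z^2)<p<p_{\max}(\HH)$. By our results, every $1$-independent model of density $p$ would percolate, the insertion tolerant ones would have exponential decay, and yet some model would have two infinite clusters. We do not expect such a phase to exist.

\begin{conjecture}
We have $p_{\max}(\Z^2)=p_{\max}(\HH)$.
\end{conjecture}

\noindent The main obstacle is Step 1 of the proof of Proposition~\ref{prop:half}. A likely dual path may rely on rare long detours, and these are destroyed when the model is cut along a line.

\subsection{The subcritical side}
\begin{question}
Does the second statement of Theorem~\ref{thm:trans} hold for the class of all $1$-independent models?
\end{question}

\begin{question}
For $p<p_{\max}(\HH)$, is there a $1$-independent model of density $p$, spliced from translates of one model on a finite box, whose open clusters have exponential tails?
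\end{question}

\noindent A positive answer to the last question would give finite certificates for lower bounds. Together with Theorem~\ref{thm:main}, it would show that $p_{\max}(\Z^2)$ is a computable number.

\end{document}
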